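\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sharp stability of mixed Sobolev constants]{The sharp quantitative Faber--Krahn inequality for fractional and mixed local and nonlocal Sobolev constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu(\Om)$ be the best constant in the Sobolev $(q,p)$-inequality on $\Om\subset\R^N$ for the energy $\alpha\|\nabla u\|_p^p+\beta[u]_s^p$. For all $0<s<1<p<\infty$ and $0<q<p_s^*$ we prove that
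$$\mu(\Om)\ge\mu(\Om^*)\big(1+c\,\A(\Om)^2\big),$$
where $\Om^*$ is a ball of the same measure, $\A$ is the Fraenkel asymmetry, and $c>0$ does not depend on $\Om$, $\alpha$ or $\beta$. The exponent $2$ and the range of $q$ are optimal. For the fractional Laplacian this answers a question of Brasco, Cinti and Vita, who obtained the exponent $3/s$. For $q<1$ we also prove the stability of the solution of the associated singular problem. The proof uses no extension problem, no free boundary regularity and no compactness. It rests on the convexity of the energy of a symmetric decreasing function with respect to the logarithm of its distribution function.
\end{abstract}

\maketitle

\section{Introduction}
Among all sets of a given volume, the ball has the smallest Sobolev constant. The Faber--Krahn and Saint-Venant inequalities are the classical instances of this principle, see P\'olya-Szeg\H{o} \cite{PS}. We ask how much the constant has to grow when the set is not a ball. Let $N\ge2$, $0<s<1<p<\infty$, and let $\alpha,\beta\ge0$ be not both zero. Put
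\begin{equation}\label{energy}
\E(u):=\alpha\int_{\R^N}|\nabla u|^p\,dx+\beta[u]_s^p,\qquad [u]_s^p:=\int_{\R^N}\int_{\R^N}\frac{|u(x)-u(y)|^p}{|x-y|^{N+ps}}\,dx\,dy.
\end{equation}
For $q>0$ and a set $\Om$ of finite positive measure, the best constant in the corresponding Sobolev $(q,p)$-inequality is
\begin{equation}\label{mu}
\mu(\Om):=\inf\Big\{\E(u):\ u=0\text{ in }\R^N\setminus\Om,\ \int_\Om|u|^q\,dx=1\Big\}.
\end{equation}

For $q=p$ this is a first eigenvalue, and for $q=1$ it is a negative power of the torsional rigidity. For $q=1-\delta\in(0,1)$ the extremals solve singular equations. This was shown by Anello-Faraci-Iannizzotto \cite{AFI} in the local case $\beta=0$ and by Ercole-Pereira \cite{EP} in the nonlocal case $\alpha=0$. In the mixed case $\alpha=\beta=1$, Garain-Ukhlov \cite{GU} proved that the extremals are the multiples of the solution of
$$
-\Delta_pu+(-\Delta_p)^su=u^{-\delta}\text{ in }\Om,\quad u>0\text{ in }\Om,\quad u=0\text{ in }\R^N\setminus\Om,\leqno{(\mathcal S)}
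$$
and that they are radial when $\Om$ is a ball. See Garain \cite{G} for a recent weighted version.

Let $\Om^*$ be the ball centered at the origin with $|\Om^*|=|\Om|$. Symmetrization gives $\mu(\Om)\ge\mu(\Om^*)$. The stability problem is to find the smallest $\gamma$ for which
\begin{equation}\label{stab}
\mu(\Om)\ge\mu(\Om^*)\big(1+c\,\A(\Om)^\gamma\big),\qquad\text{where}\quad \A(\Om):=\min_{x\in\R^N}\frac{|\Om\,\triangle\,(\Om^*+x)|}{|\Om|}.
\end{equation}

In the local case, the first stability estimates are due to Melas \cite{Me} and Hansen-Nadirashvili \cite{HN}, and Fusco-Maggi-Pratelli \cite{FMP2} proved \eqref{stab} with $\gamma=2+p$. The optimal value $\gamma=2$ was reached, for $q\ge1$, by Brasco-De Philippis-Velichkov \cite{BDV} when $p=2$ and by Fusco-Zhang \cite{FZ} for every $p$. These proofs use a selection principle and the regularity of free boundaries, and their constants are not explicit; see the survey \cite{BD}. Allen-Kriventsov-Neumayer \cite{AKN} showed that the deficit also controls the distance between the eigenfunctions.

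In the nonlocal case, Brasco-Cinti-Vita \cite{BCV} proved \eqref{stab} with $\gamma=3/s$ for $p=2$ and $q\ge1$, and asked whether it holds with $\gamma=2$. Their argument uses the Caffarelli--Silvestre extension and is tied to $p=2$. For the Faber--Krahn inequality with $p\ne2$, see Brasco-Lindgren-Parini \cite{BLP}.

In the mixed case, Biagi-Dipierro-Valdinoci-Vecchi \cite{BDVV} proved the Faber--Krahn inequality for $p=q=2$, together with a stability statement for convex sets. We are not aware of a proof of \eqref{stab} with $\gamma=2$ for any energy with $\beta>0$.

\subsection*{Our contribution:} We prove \eqref{stab} with $\gamma=2$ for all the energies \eqref{energy} at once (Theorem \ref{main}). The constant depends only on $N,s,p,q$ and can be computed from the proof. Neither the exponent nor the range of $q$ can be improved (Theorem \ref{opt}). For $q\le1$ the deficit also controls the distance to the extremal of the ball (Theorem \ref{ext}), which gives a stability estimate for $(\mathcal S)$ (Corollary \ref{sing}). When $\beta=0$ and $q\ge1$ we recover the inequalities of \cite{BDV,FZ}, with a short proof.

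The main idea is as follows. Let $u$ be almost extremal in $\Om$, with distribution function $m$, and let $v$ be a translate of its symmetric decreasing rearrangement. The functions $\max\{u,v\}$ and $\min\{u,v\}$ have distribution functions $m+a$ and $m-a$, where $a(t)$ measures the asymmetry of $\{u>t\}$. On average, their energy is at most $\E(u)$. We show that the energy of a symmetric decreasing function is convex in the logarithm of its distribution function. Hence the radial function with distribution function $\sqrt{m^2-a^2}$ also has energy at most $\E(u)$. Its support is smaller than $\Om$ by an amount of order $\A(\Om)^2$, and this is the source of the exponent $2$. It remains to control the loss in the $L^q$ norm, which involves only the interior level sets.

For this last step we compare the kernel with a quadratic one. That idea is taken from Yan-Yao \cite{YY}; Lemma \ref{center} is a version for two sets of arbitrary diameter (see also Christ \cite{Ch} for the stability of the Riesz inequality). When the local term dominates, we instead apply the quantitative isoperimetric inequality to a level set, as in \cite{HN,FMP2}.

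\subsection*{Organization:} Section 2 collects known tools and states the results. Section 3 constructs the comparison function. Section 4 estimates the asymmetry of interior level sets, and Section 5 treats the extremal of the ball. The theorems are proved in Section 6.

\subsection*{Notations:}
\begin{itemize}
\item $B$ is the unit ball, $a\wedge b=\min\{a,b\}$, and $\|u\|_q=(\int_{\R^N}|u|^q\,dx)^{1/q}$ for all $q>0$.
\item $u^*$ is the symmetric decreasing rearrangement of $|u|$.
\item For $u\ge0$ we write $E_t=\{u>t\}$ and $m(t)=|E_t|$.
\item $p_s^*=Np/(N-ps)$ if $ps<N$, and $p_s^*=\infty$ otherwise. Also $p^*=p_1^*$.
\item $c$ and $C$ are positive constants that depend only on $N,s,p,q$. Any further dependence is shown by a subscript or stated.
\end{itemize}

\section{Preliminaries and main results}
Let $X=W^{1,p}(\R^N)$ if $\alpha>0$ and $X=W^{s,p}(\R^N)$ if $\alpha=0$. For measurable $\Om$, the infimum in \eqref{mu} is taken over
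$$X(\Om):=\{u\in X:\ u=0\text{ a.e. in }\R^N\setminus\Om\}.$$
If $\Om$ is open, this space contains the closure of $C_c^\infty(\Om)$, and the two coincide for bounded Lipschitz domains. So our lower bounds also hold for the constants defined through $C_c^\infty(\Om)$.

Except in Theorem \ref{opt}(b), we assume $0<q<p_s^*$. We fix $r$ with $\max\{p,q\}<r<p_s^*$. The Sobolev inequalities \cite{DPV} give the following.

\begin{Lemma}\label{sob}
If $|\{u\ne0\}|\le|B|$, then $\|u\|_r^p\le C[u]_s^p$ for $u\in W^{s,p}(\R^N)$, and $[u]_s^p\le C\|\nabla u\|_p^p$ for $u\in W^{1,p}(\R^N)$.
\end{Lemma}

The next lemma is the Riesz inequality \cite[Theorem 3.7]{LL}, applied to the level sets of $k$. See \cite{AL} for its last assertion.

\begin{Lemma}\label{riesz}
Let $k\ge0$ be radial, nonincreasing and vanishing at infinity, and let $F\subset E$ have finite measure. Then
$$\int_F\int_{\R^N\setminus E}k(x-y)\,dy\,dx\ge\int_{F^*}\int_{\R^N\setminus E^*}k(x-y)\,dy\,dx.$$
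Moreover, the map $u\mapsto u^*$ increases neither $[u]_s$ nor $\|\nabla u\|_p$.
\end{Lemma}

We pass from nonlocal to local energies by the Bourgain--Brezis--Mironescu formula \cite{BBM,Br}.

\begin{Lemma}\label{bbm}
There is $K=K(N,p)>0$ such that $\lim_{\sigma\uparrow1}(1-\sigma)[u]_\sigma^p=K\|\nabla u\|_p^p$ for every $u\in L^p(\R^N)$. The right side is $+\infty$ if $u\notin W^{1,p}(\R^N)$.
\end{Lemma}

The quantitative isoperimetric inequality \cite{FMP1,FiMP} states that the perimeter satisfies $P(E)\ge P(E^*)(1+c_N\A(E)^2)$, with an explicit $c_N>0$. The coarea formula and H\"older's inequality give $\|\nabla u\|_p^p\ge\int P(E_t)^p|m'(t)|^{1-p}\,dt$, with equality when $u=u^*$ (see \cite{CF}). Combining the two as in \cite{FMP2} gives the next lemma.

\begin{Lemma}\label{iso}
Let $0\le u\in W^{1,p}(\R^N)$ with $m(0)<\infty$. Put
$$w(t)=\big(N|B|^{1/N}m(t)^{1-1/N}\big)^p|m'(t)|^{1-p}$$
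if $m(t)>0$, and $w(t)=0$ otherwise. Then
$$\|\nabla u^*\|_p^p=\int_0^\infty w\,dt,\qquad \|\nabla u\|_p^p-\|\nabla u^*\|_p^p\ge c_N\int_{\{m>0\}}w(t)\A(E_t)^2\,dt.$$
\end{Lemma}

\subsection*{Statement of the main results:}

\begin{Theorem}[Sharp stability]\label{main}
Let $N\ge2$, $0<s<1<p<\infty$ and $0<q<p_s^*$. There is $c=c(N,s,p,q)>0$ such that, for all $\alpha,\beta\ge0$ with $\alpha+\beta>0$ and every measurable $\Om\subset\R^N$ with $0<|\Om|<\infty$,
\begin{equation}\label{maineq}
\mu(\Om)\ge\mu(\Om^*)\big(1+c\,\A(\Om)^2\big).
\end{equation}
\end{Theorem}

If $\beta=0$, the parameter $s$ is at our disposal, so every $0<q<p^*$ is covered.

\begin{Theorem}[Optimality]\label{opt}\mbox{}
\begin{enumerate}
\item[(a)] For no choice of $\alpha,\beta$ and of the volume can the exponent $2$ in \eqref{maineq} be lowered.
\item[(b)] If $\alpha,\beta>0$ and $p_s^*\le q<p^*$, then $\mu(R\Om)/\mu(R\Om^*)\to1$ as $R\to\infty$, for every bounded open $\Om\ne\emptyset$. Hence \eqref{maineq} fails for these $q$.
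\end{enumerate}
\end{Theorem}

\begin{Theorem}[Stability of the extremal]\label{ext}
Let $\beta>0$ and $0<q\le1$, and let $U\ge0$ be the extremal for $\mu(\Om^*)$. For every $u\in X(\Om)$ with $\|u\|_q=1$ and $\E(u)\le2\mu(\Om^*)$ there is $x_0\in\R^N$ such that
$$|\Om\,\triangle\,(\Om^*+x_0)|^2+\big\||u|-U(\cdot-x_0)\big\|_1^2\le C\big(\E(u)-\mu(\Om^*)\big),$$
where $C$ depends only on $N,s,p,q,\alpha,\beta$ and $|\Om|$.
\end{Theorem}

\begin{Corollary}[The singular problem]\label{sing}
Let $0<\delta<1$. For a bounded Lipschitz domain $\Om$, let $u_\Om\in W_0^{1,p}(\Om)$ be the weak solution of $(\mathcal S)$ given by \cite{GU}. There is $x_0\in\R^N$ such that
$$|\Om\,\triangle\,(\Om^*+x_0)|^2+\|u_\Om-u_{\Om^*}(\cdot-x_0)\|_1^2\le C\Big(\int_{\Om^*}u_{\Om^*}^{1-\delta}\,dx-\int_\Om u_\Om^{1-\delta}\,dx\Big),$$
where $C$ depends only on $N,s,p,\delta$ and $|\Om|$.
\end{Corollary}

\begin{Remark}
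We do not track the dependence of $c$ on $s$, and we do not treat the weights allowed in \cite{GU}.
\end{Remark}

\section{Preliminaries for the comparison of energies}
A dilation of the variables only changes $\alpha$ and $\beta$ and multiplies $\mu$ by a constant. So we may assume from now on that
$$|\Om|=|B|,\qquad\alpha+\beta=1,$$
and we write $\Lambda=\mu(B)$. By Lemma \ref{sob},
\begin{equation}\label{apriori}
\|u\|_r^p+[u]_s^p\le C\E(u)\qquad\text{if }u\in X,\ |\{u\ne0\}|\le|B|.
\end{equation}
Together with a fixed test function, this gives $c\le\Lambda\le C$. By Lemma \ref{riesz},
\begin{equation}\label{fk}
\E(u)\ge\E(u^*)\ge\Lambda\|u\|_q^p\qquad\text{if }u\in X,\ |\{u\ne0\}|\le|B|.
\end{equation}

The following consequence of scaling will close each of our arguments.

\begin{Lemma}\label{close}
Let $0\le\eps\le1/2$ and $\lambda\ge0$. Suppose that $z=z^*\in X$ satisfies
$$|\{z>0\}|\le e^{-\eps}|B|,\qquad\|z\|_q^q\ge1-\lambda,\qquad\E(z)\le\Lambda(1+\lambda).$$
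Then $\eps\le C\lambda$.
\end{Lemma}

\begin{proof}
We may assume $\lambda\le1/2$. The function $\tilde z(x)=z(e^{-\eps/N}x)$ belongs to $X(B)$. It satisfies $\|\tilde z\|_q^q=e^\eps\|z\|_q^q$ and $\E(\tilde z)\le e^{\eps(1-ps/N)}\E(z)$. Hence
$$e^{\kappa\eps}(1-\lambda)^{p/q}\le1+\lambda,\qquad\kappa:=\frac pq+\frac{ps}N-1.$$
Since $q<p_s^*$, we have $\kappa>0$. Taking logarithms gives $\kappa\eps\le(1+2p/q)\lambda$.
\end{proof}

For $0<\sigma<1$ and sets $F\subset E$ of finite measure, let
$$I_\sigma(F,E):=\int_F\int_{\R^N\setminus E}\frac{dy\,dx}{|x-y|^{N+p\sigma}}\in[0,\infty].$$
Let $\Psi_\sigma(m_1,m_2)$ be its value on concentric balls of measures $m_1\le m_2$. We omit the index when $\sigma=s$. For $b_1<b_2$ we have
$$(b_2-b_1)^p=p(p-1)\iint_{b_1\le t<\tau<b_2}(\tau-t)^{p-2}\,dt\,d\tau.$$
Therefore, for $u\ge0$,
\begin{equation}\label{layer}
[u]_\sigma^p=\iint_{0<t<\tau}I_\sigma(E_\tau,E_t)\,d\nu,\qquad d\nu:=2p(p-1)(\tau-t)^{p-2}\,dt\,d\tau.
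\end{equation}
By Lemma \ref{riesz},
\begin{equation}\label{IPsi}
I_\sigma(F,E)\ge\Psi_\sigma(|F|,|E|).
\end{equation}

\begin{Lemma}\label{psi}\mbox{}
\begin{enumerate}
\item[(a)] $\Psi_\sigma$ is nondecreasing in $m_1$, nonincreasing in $m_2$, and homogeneous of degree $1-p\sigma/N$.
\item[(b)] If $0<m_1\le m_2$ and $0<n_1\le n_2$, then
$$\Psi_\sigma\big(\sqrt{m_1n_1},\sqrt{m_2n_2}\big)\le\tfrac12\big(\Psi_\sigma(m_1,m_2)+\Psi_\sigma(n_1,n_2)\big).$$
\item[(c)] The function $\psi(G):=\Psi(e^{-G},1)$ satisfies $0\le-\psi'(G)\le Ce^{-G}(G\wedge1)^{-ps}$ for $G>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) follows from the definition. For (b), let $\gamma=(N+p\sigma)/2$. For $\rho<|y|$, the mean of $|x-y|^{-2\gamma}$ over the sphere $|x|=\rho$ is the hypergeometric series
$$|y|^{-2\gamma}\sum_{k\ge0}\frac{(\gamma)_k\,(\gamma+1-N/2)_k}{k!\,(N/2)_k}\Big(\frac\rho{|y|}\Big)^{2k},$$
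where $(\cdot)_k$ is the rising factorial. This is Pizzetti's formula, since $\Delta|z|^{-2\gamma}=4\gamma(\gamma+1-N/2)|z|^{-2\gamma-2}$. All the coefficients are positive. Integrating term by term, we obtain
$$\Psi_\sigma(m_1,m_2)=\sum_{k\ge0}b_k\,m_1^{1+2k/N}m_2^{-(p\sigma+2k)/N},\qquad b_k>0.$$
Now apply the arithmetic--geometric mean inequality to each term.

For (c), let $\rho_1<\rho_2$ be the radii of the balls of measures $e^{-G}$ and $1$, and let $|x|=\rho_1$. Then
$$-\psi'(G)=e^{-G}\int_{|y|>\rho_2}\frac{dy}{|x-y|^{N+ps}}\le Ce^{-G}(\rho_2-\rho_1)^{-ps},$$
and $\rho_2-\rho_1\ge c(G\wedge1)$.
\end{proof}

We now define the comparison function. Let $0\le u\in X$ with $m(0)<\infty$, let $x_0\in\R^N$ and let $0<\eps\le1/2$. Put
\begin{equation}\label{defa}
B_t:=E_t^*+x_0,\qquad a(t):=|E_t\setminus B_t|,\qquad m_\pm:=m\pm a.
\end{equation}
Then $m_+(t)=|E_t\cup B_t|$ and $m_-(t)=|E_t\cap B_t|$. These are the distribution functions of the maximum and the minimum of $u$ and $u^*(\cdot-x_0)$. Consequently
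\begin{equation}\label{defn}
n:=\max\big\{\sqrt{m_+m_-},\ e^{-\eps}m\big\}
\end{equation}
is nonincreasing and right-continuous, and $e^{-\eps}m\le n\le m$. Let $z=z^*$ be the function with $|\{z>t\}|=n(t)$ for all $t\ge0$. We call $z$ the \emph{mean rearrangement} of $u$.

\begin{Proposition}\label{mean}
Let $Z\subset(0,\infty)$ be a Borel set containing every $t>0$ with $a(t)^2>\eps m(t)^2$, and let $g(t)=|(0,t)\setminus Z|$. For all $0<\sigma<1$ and $0<t<\tau$,
\begin{equation}\label{pair}
\Psi_\sigma(n(\tau),n(t))\le\big(1+C\eps\chi_Z(\tau)\big)I_\sigma(E_\tau,E_t).
\end{equation}
Moreover, $z\in X$ and
\begin{equation}\label{meanE}
\E(z)\le\E(u)+C\eps\big(\E(u)-\E(g(u))\big).
\end{equation}
If $\alpha>0$, then \eqref{meanE} also holds with $\|\nabla\cdot\|_p^p$ in place of $\E$. Here $C=C(p)$.
\end{Proposition}

\begin{proof}
\textbf{Proof of \eqref{pair}:} We may assume $m(\tau)>0$. For real numbers $b,b',d,d'$ we have
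$$\max\{b,b'\}\min\{d,d'\}+\min\{b,b'\}\max\{d,d'\}\le bd+b'd'.$$
Apply this with $b=\chi_{E_\tau}(x)$, $b'=\chi_{B_\tau}(x)$, $d=1-\chi_{E_t}(y)$ and $d'=1-\chi_{B_t}(y)$, and integrate against the kernel. We get
$$I_\sigma(E_\tau\cup B_\tau,E_t\cup B_t)+I_\sigma(E_\tau\cap B_\tau,E_t\cap B_t)\le I_\sigma(E_\tau,E_t)+I_\sigma(B_\tau,B_t).$$
Using \eqref{IPsi} on both sides, we obtain
\begin{equation}\label{sub}
\Psi_\sigma(m_+(\tau),m_+(t))+\Psi_\sigma(m_-(\tau),m_-(t))\le2I_\sigma(E_\tau,E_t).
\end{equation}

Suppose first that $n(\tau)=\sqrt{m_+m_-}(\tau)$. This is the case whenever $\tau\notin Z$, because $1-\eps\ge e^{-2\eps}$. Since $n(t)\ge\sqrt{m_+m_-}(t)$, Lemma \ref{psi}(a),(b) and \eqref{sub} give
$$\Psi_\sigma(n(\tau),n(t))\le\Psi_\sigma\big(\sqrt{m_+m_-}(\tau),\sqrt{m_+m_-}(t)\big)\le I_\sigma(E_\tau,E_t).$$
In the remaining case, $\tau\in Z$ and $n(\tau)=e^{-\eps}m(\tau)$. By Lemma \ref{psi}(a) and \eqref{IPsi},
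$$\Psi_\sigma(n(\tau),n(t))\le\Psi_\sigma\big(e^{-\eps}m(\tau),e^{-\eps}m(t)\big)\le e^{p\eps}I_\sigma(E_\tau,E_t).$$
This proves \eqref{pair}.

\noindent\textbf{Proof of \eqref{meanE}:} For $0\le b_1<b_2$ we have $g(b_2)-g(b_1)=(b_2-b_1)-|Z\cap(b_1,b_2)|$. Hence
\begin{align*}
(p-1)\iint_{b_1\le t<\tau<b_2}(\tau-t)^{p-2}\chi_Z(\tau)\,dt\,d\tau&\le(b_2-b_1)^{p-1}|Z\cap(b_1,b_2)|\\
&\le(b_2-b_1)^p-(g(b_2)-g(b_1))^p.
\end{align*}
Taking $b_1=u(y)$, $b_2=u(x)$ and integrating against the kernel, we find
$$\iint_{0<t<\tau}\chi_Z(\tau)I_\sigma(E_\tau,E_t)\,d\nu\le p\big([u]_\sigma^p-[g(u)]_\sigma^p\big)$$
whenever $[u]_\sigma<\infty$. By \eqref{layer} and \eqref{pair},
$$[z]_\sigma^p\le[u]_\sigma^p+C\eps\big([u]_\sigma^p-[g(u)]_\sigma^p\big),$$
with $C$ independent of $\sigma$. Also $z\in L^p(\R^N)$, because $n\le m$. The choice $\sigma=s$ handles the nonlocal term. If $\alpha>0$, we multiply by $1-\sigma$ and apply Lemma \ref{bbm}. This gives $z\in W^{1,p}(\R^N)$ and the inequality for the local term.
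\end{proof}

\section{Preliminaries for the symmetry of level sets}
In this section we assume that
$$0\le u\in X(\Om),\qquad\|u\|_q=1,\qquad\E(u)=\Lambda(1+D),\qquad0\le D\le1.\leqno{(\mathcal H)}$$
By \eqref{fk},
\begin{equation}\label{deficit}
\alpha\big(\|\nabla u\|_p^p-\|\nabla u^*\|_p^p\big)+\beta\big([u]_s^p-[u^*]_s^p\big)\le\Lambda D,
\end{equation}
and both terms on the left are nonnegative. By \eqref{apriori}, $\|u\|_r\le C$. Let $t_0=(2|B|)^{-1/q}$. H\"older's inequality gives $1\le\frac12+\|u\|_r^q\,m(t_0)^{1-q/r}$. Thus
\begin{equation}\label{mbounds}
c\le m(t)\le|B|\quad\text{for }0\le t\le t_0,\qquad m(t)\le Ct^{-r}\quad\text{for }t>0.
\end{equation}

We first use the nonlocal term. For sets $E,F$ of measure at most $|B|$, put
$$Q(F,E):=\int_F\int_E\big(|x-y|\wedge4\big)^2\,dy\,dx-\int_{F^*}\int_{E^*}|x-y|^2\,dy\,dx.$$
This quantity is symmetric in $E$ and $F$.

\begin{Lemma}\label{center}
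If $0<|E|\le|B|$, there is a point $x_E$ such that, for every $F$ with $|F|\le|B|$,
$$Q(F,E)\ge\frac{|E|}{N|B|}\,\big|F\setminus(F^*+x_E)\big|^2.$$
\end{Lemma}

\begin{proof}
Let $\pi$ be the nearest point projection onto the closed ball $2\overline B$. The vector field $V(x)=\int_E\pi(y-x)\,dy$ is continuous, and $V(x)\cdot x/|x|\to-2|E|$ as $|x|\to\infty$. By Brouwer's theorem it has a zero $x_E$. After a translation, $x_E=0$.

We have $|x-y|\wedge4\ge|\pi(x)-\pi(y)|$ and $\int_E\pi\,dy=0$. Expanding the squares gives
$$Q(F,E)\ge|E|\,J(F)+|F|\,J(E),\qquad J(F):=\int_F|\pi(x)|^2\,dx-\int_{F^*}|x|^2\,dx.$$
Let $\rho\le1$ be the radius of $F^*$, and let $b=|F\setminus F^*|=|F^*\setminus F|$. Since $|\pi|\ge\rho$ outside $F^*$,
$$J(F)\ge\int_{F^*\setminus F}(\rho^2-|x|^2)\,dx.$$
Since $N\ge2$, the set $\{x\in F^*:\rho^2-|x|^2\le\lambda\}$ has measure at most $\frac N2|B|\lambda$. Therefore
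$$J(F)\ge\int_0^\infty\Big(b-\frac N2|B|\lambda\Big)^+d\lambda=\frac{b^2}{N|B|}.$$
The same argument gives $J(E)\ge0$, and the lemma follows.
\end{proof}

\begin{Proposition}\label{weak}
Assume $(\mathcal H)$ and $\beta>0$. There is $x_0\in\R^N$ such that the function $a$ in \eqref{defa} satisfies
$$\int_0^Ta(t)^2\,dt\le C_T\,D/\beta\qquad\text{for every }T>0.$$
\end{Proposition}

\begin{proof}
Let $c_0=\frac12(N+ps)4^{-N-ps-2}$. The kernel $|z|^{-N-ps}-c_0(16-|z|^2)^+$ is nonnegative and radially nonincreasing. Applying Lemma \ref{riesz} to it, we get
$$I(F,E)\ge\Psi(|F|,|E|)+c_0Q(F,E)\qquad\text{for }F\subset E,\ |E|\le|B|.$$
By \eqref{layer} and \eqref{deficit},
$$\int_0^\infty\int_0^\infty|t-\theta|^{p-2}Q(E_t,E_\theta)\,dt\,d\theta\le CD/\beta.$$

Let $\ell=t_0/5$. Choose $\theta_1\in(0,\ell)$ and $\theta_2\in(4\ell,5\ell)$ at which the inner integral is at most $CD/\beta$. Let $x_i$ be the point given by Lemma \ref{center} for $E_{\theta_i}$, and put $a_i(t)=|E_t\setminus(E_t^*+x_i)|$. By \eqref{mbounds},
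\begin{equation}\label{ai}
\int_0^\infty|t-\theta_i|^{p-2}a_i(t)^2\,dt\le CD/\beta,\qquad i=1,2.
\end{equation}

On $(2\ell,3\ell)$ both weights are bounded below. So, for some $t$ in this interval,
$$|(E_t^*+x_1)\setminus(E_t^*+x_2)|\le a_1(t)+a_2(t)\le C\sqrt{D/\beta}.$$
These two balls have radius between $c$ and $1$. Hence $|x_1-x_2|\wedge1\le C\sqrt{D/\beta}$, and therefore
$$a_1(t)\le a_2(t)+C\sqrt{D/\beta}\qquad\text{for every }t>0.$$
Take $x_0=x_1$. The claim follows from \eqref{ai}, used with $i=2$ for $t<2\ell$ and with $i=1$ for $2\ell\le t<T$.
\end{proof}

When the local term dominates, one good level will be enough.

\begin{Proposition}\label{level}
Assume $(\mathcal H)$ and $\alpha\ge1/2$, and let $0<\theta_0\le t_0/2$. There are $\theta\in(0,\theta_0)$ and $x_0\in\R^N$ such that
\begin{equation}\label{lev1}
a(\theta)^2\le C_{\theta_0}D\,m(\theta)^2
\end{equation}
and
\begin{equation}\label{lev2}
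\log\frac{m(t)}{m(\tau)}\ge c_{\theta_0}\big((\tau-t)\wedge1\big)\qquad\text{if }0<t<\theta<\tau\text{ and }m(\tau)>0.
\end{equation}
\end{Proposition}

\begin{proof}
By Lemma \ref{iso} and \eqref{deficit}, we have $\int w\,dt\le C$ and $\int w\A(E_t)^2\,dt\le CD$. Also $\int|m'|\,dt\le|B|$. Consider the three conditions
$$|m'(\theta)|\le\frac C{\theta_0},\qquad w(\theta)\A(E_\theta)^2\le\frac{CD}{\theta_0},\qquad\sup_{0<t<\theta<\tau}\frac1{\tau-t}\int_t^\tau w\le\frac C{\theta_0}.$$
For $C$ large, each of them fails on a subset of $(0,\theta_0)$ of measure at most $\theta_0/4$. This follows from Chebyshev's inequality and the weak type estimate for the uncentered maximal function. So all three hold at some $\theta\in(0,\theta_0)$.

The first condition and \eqref{mbounds} give $w(\theta)\ge c_{\theta_0}$. The second then gives $\A(E_\theta)^2\le C_{\theta_0}D$. Choosing for $x_0$ an optimal center of $E_\theta$, we get \eqref{lev1}.

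On $(0,t_0)$ we have $w^{-1/(p-1)}\le C|m'|/m$, by \eqref{mbounds}. Hence, for $0<t<\theta<\tau\le t_0$,
$$(\tau-t)^p\le\Big(\int_t^\tau w\Big)\Big(\int_t^\tau w^{-\frac1{p-1}}\Big)^{p-1}\le C_{\theta_0}(\tau-t)\Big(\log\frac{m(t)}{m(\tau)}\Big)^{p-1}.$$
This is \eqref{lev2} for $\tau\le t_0$. For $\tau>t_0$, use $m(\tau)\le m(t_0)$ and $t_0-t\ge t_0/2$.
\end{proof}

\section{Preliminaries for the stability of the extremal}
By the compactness of the Sobolev embedding and Lemma \ref{riesz}, there is $U=U^*\in X(B)$ with $\|U\|_q=1$ and $\E(U)=\Lambda$. For $v\ge0$ and $k>0$, the increments of $v\wedge k$ and $(v-k)^+$ have the same sign. Therefore
\begin{equation}\label{split}
\E(v\wedge k)+\E((v-k)^+)\le\E(v).
\end{equation}

\begin{Lemma}\label{ball}
Let $0<q\le1$. Then $\|U\|_\infty\le C$. If $0\le v\in X(B)$, $\|v\|_q=1$ and $\E(v)\le\Lambda(1+D)$ with $0\le D\le1$, then
\begin{equation}\label{balleq}
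\|v-U\|_1\le C\sqrt D.
\end{equation}
In particular, $U$ is the only nonnegative extremal.
\end{Lemma}

\begin{proof}
\textbf{Boundedness:} Let $y(k)=\|(U-k)^+\|_1$ for $k\ge1$. By \eqref{split} and \eqref{fk},
$$\E((U-k)^+)\le\Lambda\big(1-\|U\wedge k\|_q^p\big)\le C\int(U^q-k^q)^+\,dx\le Cy(k).$$
H\"older's inequality and \eqref{apriori} give $y(k)\le C|\{U>k\}|^{1-1/r}y(k)^{1/p}$. Since $-y'(k)=|\{U>k\}|$ a.e., this means
$$-y'\ge cy^\vartheta,\qquad\vartheta=\frac{1-1/p}{1-1/r}<1.$$
As $y(1)\le C$, the function $y$ vanishes at some $k\le C$.

\noindent\textbf{Stability:} Let $W=((v^p+U^p)/2)^{1/p}$. By the hidden convexity of $\E$, which is the triangle inequality in $\ell^p$ (see \cite{BF}), we have $\E(W)\le\Lambda(1+D/2)$. So \eqref{fk} gives $\|W\|_q^q\le1+D$. Since $p>q$, homogeneity and a Taylor expansion give
$$W^q-\frac{v^q+U^q}2\ge c\,\frac{(v^q-U^q)^2}{v^q+U^q}.$$
Integrating and using the Cauchy--Schwarz inequality, we obtain
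\begin{equation}\label{qdist}
\|v^q-U^q\|_1\le C\sqrt D.
\end{equation}

Fix $T\le C$ with $T\ge\max\{1,2\|U\|_\infty\}$. Then $|v\wedge T-U|\le C|v^q-U^q|$. Moreover, \eqref{qdist} bounds both $|\{v>T\}|$ and $\int(v^q-T^q)^+\,dx$ by $C\sqrt D$. By \eqref{split} and \eqref{fk},
$$\E((v-T)^+)\le\Lambda\big(1+D-\|v\wedge T\|_q^p\big)\le C\sqrt D.$$
Hence, by \eqref{apriori},
$$\|(v-T)^+\|_1\le|\{v>T\}|^{1-1/p}\|(v-T)^+\|_p\le C\sqrt D.$$
These estimates give \eqref{balleq}.
\end{proof}

\section{Proof of the main results}
\subsection{Proof of the stability result}\label{sec61}
\textbf{Proof of Theorem \ref{main}:} We have $\A(\Om)\le2$ and $\E(|u|)\le\E(u)$. So it suffices to prove $\A(\Om)^2\le CD$ for every $u$ satisfying $(\mathcal H)$. For a point $x_0$ to be chosen, put
\begin{equation}\label{eps}
b:=\frac{|\Om\setminus(B+x_0)|}{|B|},\qquad\eps:=\frac{b^2}2\le\frac12.
\end{equation}
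Then $\A(\Om)^2\le8\eps$, and our goal is $\eps\le CD$. We may assume $\eps>0$.

Let $a$, $n$ and $z$ be defined by \eqref{defa} and \eqref{defn}. Up to null sets, $E_0\subset\Om$ and $B_0\subset B+x_0$. Thus $m_\pm(0)\le(1\pm b)|B|$. Since $\sqrt{1-b^2}\le e^{-\eps}$, we get
\begin{equation}\label{support}
n(0)\le e^{-\eps}|B|.
\end{equation}
In each of the two cases below, $\eta\in(0,1)$ is a small constant fixed at the end. The threshold $\beta_0=\beta_0(N,s,p,q)\in(0,1/2]$ is fixed in Case 2.

\medskip
\noindent\textbf{Case 1: $\beta\ge\beta_0$.} Take $x_0$ from Proposition \ref{weak}. Let
$$Z:=\{t>0:\ a(t)^2>\eta\eps\,m(t)^2\},\qquad g(t):=|(0,t)\setminus Z|,$$
and
$$\zeta:=\int_Zm\,dt=\|u-g(u)\|_1.$$
We have $0\le u-g(u)\le u$ and $\|u\|_r\le C$. So H\"older's inequality gives $\|u-g(u)\|_q\le C\zeta^\vartheta$ for some $\vartheta=\vartheta(q,r)>0$.

Next, $u(x)-g(u(x))=|Z\cap(0,u(x))|$. Hence both quantities
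$$1-\|g(u)\|_q^q\qquad\text{and}\qquad\int_Zm\,d(t^q)=\int_{\R^N}\int_{Z\cap(0,u(x))}d(t^q)\,dx$$
are at most $\int(u-g(u))^q\,dx$ if $q\le1$, and at most $q\int u^{q-1}(u-g(u))\,dx\le q\|u-g(u)\|_q$ if $q>1$. Consequently there is $\zeta_\eta>0$ such that $\zeta\le\zeta_\eta$ implies
\begin{equation}\label{small}
\|g(u)\|_q^p\ge1-\eta,\qquad\int_Zm\,d(t^q)\le\eta.
\end{equation}

By \eqref{mbounds} we can choose $T=T_\eta$ with $\int_T^\infty m\,dt\le\zeta_\eta/2$. If $\zeta>\zeta_\eta$, then the definition of $Z$ and Proposition \ref{weak} give
$$\frac{\zeta_\eta}2\le\int_{Z\cap(0,T)}m\,dt\le\frac1{\sqrt{\eta\eps}}\int_0^Ta\,dt\le C_\eta\Big(\frac D{\beta\eps}\Big)^{1/2}.$$
Thus $\eps\le C_\eta D/\beta$.

Now let $\zeta\le\zeta_\eta$. We have $n\ge(1-\eta\eps)m$ outside $Z$, and $n\ge(1-\eps)m$ on $Z$. By \eqref{small},
$$\|z\|_q^q=\int_0^\infty n\,d(t^q)\ge1-2\eta\eps.$$
By \eqref{fk} and \eqref{small}, $\E(g(u))\ge\Lambda(1-\eta)$. So Proposition \ref{mean} gives
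$$\E(z)\le\Lambda\big(1+D+C\eps(D+\eta)\big).$$
By \eqref{support} and Lemma \ref{close}, $\eps\le C(\eta\eps+D)$, with $C$ independent of $\eta$. We fix $\eta$ with $C\eta\le1/2$. In both alternatives we have proved
\begin{equation}\label{case1}
\eps\le CD/\beta.
\end{equation}
This argument is valid for every $\beta>0$.

\medskip
\noindent\textbf{Case 2: $\beta\le\beta_0$.} Here $\alpha\ge1/2$. Choose $\theta_0=\theta_0(\eta)\le t_0/2$ so small that
\begin{equation}\label{theta0}
\theta_0^q|B|\le\eta,\qquad\|(u-\theta_0)^+\|_q^p\ge1-\eta.
\end{equation}
The choice is independent of $u$, by the triangle inequality if $q\ge1$ and by the subadditivity of $t^q$ if $q<1$. Take $\theta$ and $x_0$ from Proposition \ref{level}.

Write $n(\theta)=e^{-h}m(\theta)$. Then $0\le h\le\eps\le1/2$, and \eqref{lev1} gives
\begin{equation}\label{h}
h\le2(1-e^{-h})\le2\,\frac{a(\theta)^2}{m(\theta)^2}\le C_\eta D.
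\end{equation}
Define
$$\hat n:=n\ \text{ on }[0,\theta),\qquad\hat n:=e^{-h}m\ \text{ on }[\theta,\infty).$$
This function is nonincreasing and right-continuous, and $e^{-\eps}m\le\hat n\le m$. Let $\hat z=\hat z^*$ have distribution function $\hat n$. By \eqref{theta0} and \eqref{h},
\begin{equation}\label{hatq}
\|\hat z\|_q^q\ge1-\eps\theta^q|B|-h\ge1-\eta\eps-C_\eta D.
\end{equation}

\noindent\textbf{Estimate of the local term:} The function $\hat z\wedge\theta$ is the mean rearrangement of $u\wedge\theta$. The function $(\hat z-\theta)^+$ is a dilate of $(u^*-\theta)^+$, by the factor $e^{-h/N}$. We apply Proposition \ref{mean} with $Z=(0,\infty)$ to the first and Lemma \ref{riesz} to the second. This shows that $\hat z\in W^{1,p}(\R^N)$ and
$$\|\nabla\hat z\|_p^p\le(1+C\eps)\|\nabla(u\wedge\theta)\|_p^p+e^{ph}\|\nabla(u-\theta)^+\|_p^p.$$
By \eqref{split}, \eqref{fk} and \eqref{theta0}, we have $\E(u\wedge\theta)\le\Lambda(D+\eta)$. Using also \eqref{h}, we obtain
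\begin{equation}\label{hatloc}
\alpha\|\nabla\hat z\|_p^p\le\alpha\|\nabla u\|_p^p+C\eta\eps+C_\eta D.
\end{equation}

\noindent\textbf{Estimate of the nonlocal term:} If $t<\tau<\theta$ or $\theta\le t<\tau$, then
$$\Psi(\hat n(\tau),\hat n(t))\le(1+C\eps)I(E_\tau,E_t).$$
This follows from \eqref{pair} in the first range, and from homogeneity and \eqref{IPsi} in the second.

Now let $0<t<\theta<\tau$ with $m(\tau)>0$. Put
$$G=\log\frac{m(t)}{m(\tau)},\qquad\hat G=\log\frac{\hat n(t)}{\hat n(\tau)}.$$
Clearly $\hat G\ge G-\eps$. We claim that also $\hat G\ge G/2$. Let $\lambda=m(t)/m(\theta)\ge1$. Since $m_++m_-=2m$, the inequality $m_\pm(t)\ge\lambda m_\pm(\theta)$ holds for at least one choice of sign. For the other sign, $m_\mp(t)\ge m_\mp(\theta)$. Hence $n(t)\ge\sqrt\lambda\,n(\theta)$. Since $n(\theta)/\hat n(\tau)=m(\theta)/m(\tau)$, the claim follows.

By Lemma \ref{psi}(c),
$$\psi(\hat G)\le\psi(G)+C\eps e^{-G}(G\wedge1)^{-ps}.$$
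We have $\Psi(\hat n(\tau),\hat n(t))=\hat n(t)^{1-ps/N}\psi(\hat G)$ and $c\le m(t)\le|B|$. So \eqref{IPsi} and \eqref{lev2} give
$$\Psi(\hat n(\tau),\hat n(t))\le(1+C\eps)I(E_\tau,E_t)+C_\eta\,\eps\,m(\tau)\big((\tau-t)\wedge1\big)^{-ps}.$$
The last term is $\nu$-integrable over $\{0<t<\theta<\tau\}$. Indeed, by \eqref{mbounds},
$$\iint_{0<t<\theta<\tau}m(\tau)\big((\tau-t)\wedge1\big)^{-ps}\,d\nu\le C\int_0^1\ell^{\,p-1-ps}\,d\ell+C\int_1^\infty\ell^{\,p-2-r}\,d\ell\le C.$$
Since $[u]_s^p\le C$ by \eqref{apriori}, formula \eqref{layer} yields
\begin{equation}\label{hatnon}
[\hat z]_s^p\le[u]_s^p+C_\eta\eps.
\end{equation}

\noindent\textbf{Conclusion:} By \eqref{support}, \eqref{hatq}, \eqref{hatloc} and \eqref{hatnon}, we can apply Lemma \ref{close} to $\hat z$. It gives
$$\eps\le C\eta\eps+C_\eta\beta_0\,\eps+C_\eta D,$$
with $C$ independent of $\eta$. We first fix $\eta$ with $C\eta\le1/4$, and then $\beta_0$ with $C_\eta\beta_0\le1/4$. Then $\eps\le CD$. Together with \eqref{case1} for $\beta\ge\beta_0$, this proves the theorem.\qed

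\subsection{Proof of the optimality result}
\textbf{Proof of Theorem \ref{opt}:} (a) We keep the normalization of Section 3. Let $M_\lambda=\mathrm{diag}(e^\lambda,e^{-\lambda},1,\dots,1)$ and $\Om_\lambda=M_\lambda B$. The function $U\circ M_\lambda^{-1}$ is admissible for $\mu(\Om_\lambda)$, and its energy is
$$f(\lambda)=\alpha\int_{\R^N}|M_\lambda^{-1}\nabla U|^p\,dx+\beta\int_{\R^N}\int_{\R^N}\frac{|U(x)-U(y)|^p}{|M_\lambda(x-y)|^{N+ps}}\,dx\,dy.$$
For $\gamma\in\R$ and $|\lambda|\le1$, each $\lambda$-derivative of $|M_\lambda\xi|^\gamma$ is bounded by a constant times $|\xi|^\gamma$. So $f$ is smooth. It is also even, as one sees by exchanging the first two coordinates, since $U$ is radial. Hence $\mu(\Om_\lambda)\le\Lambda+C\lambda^2$ for $|\lambda|\le1$.

On the other hand, $\Om_\lambda$ and $B$ are convex and symmetric about the origin. By the Brunn--Minkowski inequality, $|\Om_\lambda\cap(B+x)|$ is largest at $x=0$. Thus $\A(\Om_\lambda)=|\Om_\lambda\triangle B|/|B|\ge c|\lambda|$, which proves (a).

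(b) In this range $ps<N$. Let $\mu_\infty$ be the infimum of $\E(u)/\|u\|_q^p$ over all compactly supported $u\in W^{1,p}(\R^N)\setminus\{0\}$. The inequalities
$$\|u\|_{p_s^*}\le C[u]_s,\qquad\|u\|_q\le C\|\nabla u\|_p^\vartheta\|u\|_{p_s^*}^{1-\vartheta},$$
with a suitable $\vartheta\in[0,1)$, show that $\mu_\infty>0$. For large $R$, any given compactly supported function has a translate in $X(R\Om)$, and another in $X(R\Om^*)$. So $\mu(R\Om)$ and $\mu(R\Om^*)$ both tend to $\mu_\infty$. Since $\A(R\Om)=\A(\Om)$, inequality \eqref{maineq} fails for large $R$ whenever $\A(\Om)>0$.\qed

\subsection{Proof of the results for the extremal and the singular problem}
\textbf{Proof of Theorem \ref{ext}:} We normalize as in Section 3 and replace $u$ by $|u|$, so that $(\mathcal H)$ holds. Take $x_0$ from Proposition \ref{weak}. By \eqref{eps} and \eqref{case1},
$$|\Om\,\triangle\,(B+x_0)|^2\le CD/\beta.$$

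Let $v=u^*(\cdot-x_0)$, and fix $T$ with $\|U\|_\infty\le T\le C$. By Lemma \ref{ball}, $\|u^*-U\|_1\le C\sqrt D$. In particular,
$$\|(u-T)^+\|_1=\|(v-T)^+\|_1\le C\sqrt D.$$
By Proposition \ref{weak},
$$\|u\wedge T-v\wedge T\|_1=2\int_0^Ta\,dt\le C\sqrt{D/\beta}.$$
Adding these estimates, we get $\|u-U(\cdot-x_0)\|_1\le C\sqrt{D/\beta}$.\qed

\medskip
\noindent\textbf{Proof of Corollary \ref{sing}:} Let $q=1-\delta$, $\alpha=\beta=1$ and $\mathcal T(\Om)=\int_\Om u_\Om^q\,dx$. Here the constants may depend on $|\Om|$. By \cite[Theorem 2.19]{GU} and its proof,
$$\E(u_\Om)=\mathcal T(\Om),\qquad\mu(\Om)=\mathcal T(\Om)^{1-p/q},$$
and $\mathcal T(\Om)^{-1/q}u_\Om$ is an extremal for $\mu(\Om)$. In particular, $\mathcal T(\Om)\le\mathcal T(\Om^*)\le C$, and $\|u_\Om\|_1\le C$ by Lemma \ref{sob}.

If $\mu(\Om)>2\mu(\Om^*)$, then $\mathcal T(\Om^*)-\mathcal T(\Om)\ge c$, and the claim holds with any $x_0$. Otherwise, the three differences
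$$\mathcal T(\Om^*)-\mathcal T(\Om),\qquad\mathcal T(\Om^*)^{1/q}-\mathcal T(\Om)^{1/q},\qquad\mu(\Om)-\mu(\Om^*)$$
are comparable and bounded. The claim then follows from Theorem \ref{ext} applied to $\mathcal T(\Om)^{-1/q}u_\Om$.\qed

\end{document}
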